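\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcounter{theorem}
\newtheorem{theorem}[theorem]{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}

\title[When traces classify maps]{When traces classify maps into uniform tracial sequence algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly when $^*$-homomorphisms from nuclear $C^*$-algebras into a uniform tracial sequence algebra are classified by traces. In the absence of finite dimensional representations, this happens if and only if the sequence algebra has real rank zero, if and only if it has stable rank one, and uniqueness alone implies existence. We also show that existence can fail for nuclear codomains. The examples give a negative answer to the trace problem and a non-trivial $W^*$-bundle with hyperfinite II$_1$ fibres.
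\end{abstract}

\maketitle

\renewcommand*{\thetheorem}{\Alph{theorem}}
\section*{Introduction}

Connes' theorem \cite{Co76} implies that a map from a separable nuclear $C^*$-algebra into an ultrapower of a II$_1$ factor is determined up to unitary equivalence by its trace. For a $C^*$-algebra $B$ with many traces, the natural replacement for this ultrapower is the uniform tracial sequence algebra $B^\infty$, in which bounded sequences are identified when their difference tends to zero in $2$-norm uniformly over $T(B)$. Castillejos, Evington, Tikuisis and White classified maps from separable nuclear $C^*$-algebras into $B^\infty$ by traces when $B$ is separable, nuclear and $\mathcal Z$-stable with $T(B)$ compact and non-empty \cite[Theorem A]{CETW}. Their proof glues von Neumann algebraic solutions using complemented partitions of unity (CPoU), which consist of approximately central projections. The classification was extended to tracially complete codomains with CPoU in \cite{TC}, where CPoU is also derived from uniform property $\Gamma$ without nuclearity.

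These hypotheses have since become much better understood. CPoU gives real rank zero and stable rank one at the tracial level \cite{TC,ET}. For simple unital $B$, Fu showed that stable rank one gives real rank zero of the tracial ultrapower \cite{Fu}. When $B$ is also separable, nuclear and non-elementary, the latter condition implies uniform property $\Gamma$ by a theorem of OpenAI \cite{OAI}, following a partial result of Vaccaro \cite{Va}. Evington, Hua, Schafhauser, Seth, Tikuisis and White \cite{EHSSTW} study \emph{regular} tracially complete $C^*$-algebras, characterised by real rank zero together with classification of projections, and obtain hyperfiniteness in the amenable case. On the other hand, Toms has constructed a simple nuclear $C^*$-algebra for which traces fail to classify projections over the tracial completion \cite{To}. So some hypothesis on $B$ is needed.

The aim of this paper is to identify that hypothesis exactly. In the following theorem $B$ need not be nuclear, simple, separable or unital, and no comparison, divisibility or central sequence condition is assumed.

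\begin{theorem}\label{thm:A}
Let $B$ be a $C^*$-algebra with $T(B)$ compact and non-empty, and with no finite dimensional representations. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item For every separable nuclear $C^*$-algebra $A$, every continuous affine map $\alpha:T(B^\infty)\to T(A)$ is induced by a $^*$-homomorphism $A\to B^\infty$, which is unique up to unitary equivalence.
\item For every separable nuclear $C^*$-algebra $A$, any two $^*$-homomorphisms $A\to B^\infty$ which agree on $T(B^\infty)$ are unitarily equivalent.
\item $B^\infty$ has stable rank one.
\item $B^\infty$ has real rank zero.
\end{enumerate}
The absence of finite dimensional representations is necessary for {\rm(i)}. Without it, each of {\rm(iii)} and {\rm(iv)} still implies {\rm(ii)}, and {\rm(ii)} implies {\rm(iii)} provided $B$ has no characters.
\end{theorem}

For simple separable unital nuclear $B$, the implication (iv)$\Rightarrow$(i) can be obtained by combining \cite{OAI} with \cite{CETW}. That route passes through central sequences, which are unavailable in general. For example, $C([0,1])\otimes C^*_r(\mathbb F_2)$ does not have CPoU, but is covered by the next result. For projections in trivial bundles of this kind, see the earlier work of Farah and Vaccaro \cite{FV}.

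\begin{corollary}\label{cor:B}
Let $B$ be as in Theorem \ref{thm:A}. Conditions {\rm(i)--(iv)} hold if $B$ has stable rank one, if $B$ has real rank zero, or if $B=C(K)\otimes D$ with $K$ compact Hausdorff and $D$ unital with a unique trace. When $B$ is separable and nuclear, they hold if and only if $B$ has uniform property $\Gamma$.
\end{corollary}

Toms' obstruction concerns uniqueness, and one might hope that existence holds unconditionally. It does not, even for the smallest domains. Write $\overline B$ for Ozawa's uniform tracial completion of $B$ \cite{Oz13}.

\begin{theorem}\label{thm:C}
\begin{enumerate}[\rm(i)]
\item There is a simple unital infinite dimensional AH algebra $B$ such that $M_2$ does not embed unitally into $B^\infty$. Moreover, $B^\infty$ has a trace outside the closed convex hull of the limit traces, and $\overline B$ has a trace which is not continuous for the uniform $2$-norm.
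\item There is a separable unital nuclear $C^*$-algebra $B$ with no finite dimensional representations, such that $\overline B$ is a $W^*$-bundle with all fibres the hyperfinite II$_1$ factor, but no projection in $B^\infty$ has constant trace $1/2$. In particular, this $W^*$-bundle is not trivial.
\end{enumerate}
\end{theorem}

Part (i) answers the trace problem \cite[Question 1.1]{TC} negatively, and part (ii) does the same for the triviality problem for bundles of hyperfinite II$_1$ factors arising from \cite{Oz13}. (A non-locally trivial bundle with a fixed non-amenable fibre was found by Mommaerts \cite{Mo}.) We do not know whether the existence statement in Theorem \ref{thm:A}(i), taken alone, implies the other conditions.

To prove Theorem \ref{thm:A}, we add local solutions with square root weights instead of cutting them by projections. Producing intertwiners from random sums and a maximality argument goes back to Haagerup \cite{Ha85}. Weighted sums with bounded fourth moment, followed by truncation, are used in \cite{OAI} to construct central sequences, with the summands centred by means of comparison and divisibility. Our main observation is that centring is unnecessary. It is enough to choose each summand so that a \emph{single} first order term has the right sign at every trace. Such a choice is supplied by real rank zero, by stable rank one, and also by uniqueness itself.

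\numberwithin{theorem}{section}
\section{Preliminaries}

Traces are tracial states, and $\|b\|_{2,\tau}:=\tau(b^*b)^{1/2}$. In this section and the next, $B$ is a unital $C^*$-algebra and $X$ is a non-empty closed face of $T(B)$. Set
\[
B^\infty:=\ell^\infty(B)/\{(b_n):\textstyle\sup_{\tau\in X}\|b_n\|_{2,\tau}\to0\}.
\]
This covers the setting of Theorem \ref{thm:A}. Indeed, if $B$ is non-unital and $T(B)$ is compact, then $X=T(B)$ is a closed face of the trace simplex of the unitisation. Passing to the unitisation does not change $B^\infty$, as an approximate unit converges to $1$ uniformly in $2$-norm by Dini's theorem.

Let $T_\infty$ be the set of \emph{limit traces} $(b_n)\mapsto\lim_{n\to\omega}\tau_n(b_n)$, where $\tau_n\in X$ and $\omega$ is a free ultrafilter. For self-adjoint $b=(b_n)$,
\begin{equation}\label{eq:limsup}
\sup_{\tau\in T_\infty}\tau(b)=\limsup_n\sup_{\tau\in X}\tau(b_n).
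\end{equation}
In particular, $T_\infty$ is a faithful family, so isometries in $B^\infty$ are unitaries. We regard elements of $B$ as constant sequences. Limit traces then restrict to elements of $X$.

We use Kirchberg's $\e$-test in the form \cite[Lemma 1.1]{CETW}. It says that, given non-empty sets $X_n$ and functions $f_n^{(k)}:X_n\to[0,\infty]$ for $k,n\in\mathbb N$, if any finitely many of the quantities $\limsup_nf_n^{(k)}(x_n)$ can be made arbitrarily small simultaneously, then one sequence $(x_n)$ makes them all zero. We also use freely that real rank zero and stable rank one pass to matrix algebras, quotients, hereditary subalgebras and unitisations (see \cite{BP91} and \cite[Section V.3]{Bla06}).

Call $\tau\in X$ \emph{finite dimensional} if its GNS representation $\pi_\tau$ is finite dimensional.

\begin{lemma}\label{lem:limit}
Let $\tau\in T_\infty$, let $\M:=\pi_\tau(B^\infty)''$, and let $E$ be the centre-valued trace of $\M$.
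\begin{enumerate}[\rm(i)]
\item The map $\ell^\infty(B)\to\M$ is surjective.
\item If $b\in B^\infty$ is self-adjoint and $\sigma(b)\geq0$ for all $\sigma\in T_\infty$, then $E(\pi_\tau(b))\geq0$.
\item If $X$ contains no character, then $\M$ has no abelian summand. If $X$ contains no finite dimensional trace, then $\M$ is type II$_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau=\lim_\omega\tau_n$. By Kaplansky's density theorem, $\ell^\infty(B)$ maps onto the tracial ultraproduct of the algebras $\M_n:=\pi_{\tau_n}(B)''$. This ultraproduct is therefore $\M$, giving (i).

The centre-valued trace $E_n$ of $\M_n$ satisfies $\|y-E_n(y)\|_2\leq\sup_u\|y-uyu^*\|_2$, where $u$ ranges over unitaries. So the centre of $\M$ is the ultraproduct of the centres, and $E$ is induced by $(E_n)$. As $X$ is a closed face, all normal traces on $\M_n$ restrict to elements of $X$. Thus $E_n(\pi_{\tau_n}(b_n))\geq\inf_{\sigma\in X}\sigma(b_n)$ for self-adjoint $b_n$, and (ii) follows from \eqref{eq:limsup}.

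If $\M$ has a type I$_k$ summand, then the traces in $X$ which factor through the largest $k$-subhomogeneous quotient of $B$ form a non-empty closed face. An extreme point of this face comes from an irreducible representation of dimension at most $k$. This proves (iii).
\end{proof}

The next lemma lets us perturb a contraction by an element which is controlled only in fourth moment. Write $\check z:=z\min(1,|z|^{-1})$ for the truncation of $z$ to a contraction.

\begin{lemma}\label{lem:trunc}
Let $\sigma$ be a trace on a unital $C^*$-algebra. Let $x$ be a contraction, let $0\leq d\leq1-|x|$ and $0\leq d'\leq1-|x^*|$, and put $x[z]:=x+d'^{1/2}zd^{1/2}$.
\begin{enumerate}[\rm(i)]
\item If $z$ is a contraction, so is $x[z]$.
\item $\sigma(|x[\check z]|^2)\geq\sigma(|x[z]|^2)-\sigma(|z|^4)$ for all $z$.
\item $\|\check zf-g\check z\|_{2,\sigma}\leq\|zf-gz\|_{2,\sigma}$ for all $z$ and all self-adjoint $f,g$.
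\end{enumerate}
\end{lemma}

\begin{proof}
For unit vectors $\xi,\eta$ in a representation and a contraction $z$,
\[
|\langle x[z]\xi,\eta\rangle|\leq\||x|^{1/2}\xi\|\,\||x^*|^{1/2}\eta\|+\|d^{1/2}\xi\|\,\|d'^{1/2}\eta\|\leq1.
\]
This is (i). Since $|z-\check z|=(|z|-1)_+$ and $x[\check z]$ is a contraction,
\[
\sigma(|x[z]|^2)-\sigma(|x[\check z]|^2)\leq\sigma\big(2(|z|-1)_++(|z|-1)_+^2\big)\leq\sigma(|z|^4).
\]
For (iii), take $Z=\left(\begin{smallmatrix}0&z\\z^*&0\end{smallmatrix}\right)$ and $Y=\mathrm{diag}(g,f)$. There is a positive measure $\mu$ such that $\|[F(Z),Y]\|_2^2=\int|F(s)-F(t)|^2\,d\mu(s,t)$ for all continuous $F$. Compare $F(t)=t$ with $F(t)=\max(-1,\min(t,1))$.
\end{proof}

\section{Results}

We begin with the condition which replaces CPoU in our arguments.

\begin{definition}
A set $\Y$ of contractions in $B^\infty$ is \emph{balanced} if for all $w\in B^\infty$ and $\e>0$ there is $y\in\Y$ with $\re\sigma(yw)\geq-\e$ for all $\sigma\in T_\infty$.

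For a contraction $s\in B^\infty$ with $s^2=0$, put $h_s:=\min(2s^*s,1)$ and $k_s:=(2s^*s-1)_+$. Let $\mathcal C(s)$ be the set of contractions $c\in B^\infty$ with
\[
h_sc=c=ch_s\quad\text{and}\quad\sigma(c^*c)\geq\sigma(2k_s^2-h_s^2),\quad\sigma\in T_\infty.
\]
We say that $B^\infty$ has \emph{enough signs} if every $\mathcal C(s)$ is balanced.
\end{definition}

If $s$ is a partial isometry, then $\mathcal C(s)$ is the unitary group of the corner given by $s^*s$.

\begin{proposition}\label{prop:signs}
If $B^\infty$ satisfies any of conditions {\rm(ii)}, {\rm(iii)} or {\rm(iv)} of Theorem \ref{thm:A}, then it has enough signs.
\end{proposition}

\begin{proof}
Fix $s$, a contraction $w$, and $\e>0$. Write $h=h_s$, $k=k_s$ and $w_0=kwk$, and note that $hk=k$. It suffices to find a contraction $u$ with
\begin{equation}\label{eq:u}
uh=hu,\qquad ku^*uk=k^2,\qquad \re\sigma(uw_0)\geq-\e\quad(\sigma\in T_\infty).
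\end{equation}
Indeed, $c:=kuk$ then satisfies $hc=c=ch$ and $\re\sigma(cw)\geq-\e$, while
\[
\sigma(c^*c)=\sigma(ku^*h^2uk)-\sigma(ku^*(h^2-k^2)uk)\geq\sigma(k^2)-\sigma(h^2-k^2).
\]

The algebra $D:=\overline{kB^\infty k}+\mathbb C1$ commutes with $h$. Under (iii), approximate $w_0$ within $\e$ by an invertible $g\in D$, and let $u$ be the unitary with $ug=|g|$. Under (iv), do the same with $\re w_0$ and a self-adjoint invertible $g$. Then $u=u^*$, so $\re\sigma(uw_0)=\sigma(u\re w_0)$. In both cases \eqref{eq:u} holds.

Now assume (ii). Let $A$ be the universal $C^*$-algebra generated by positive contractions $e_1,e_2$ and a contraction $y$, subject to $e_1e_2=0$ and $e_1y=y=ye_2$. As $y^2=0$, the ideal $C^*(y)$ is a quotient of the cone over $M_2$, and $A/C^*(y)$ is commutative. So $A$ is nuclear. A non-zero word in the generators is a power of $e_1$ or $e_2$, or an alternating word in $y$ and $y^*$. Alternating words of odd length vanish under all bounded traces, so a bounded trace on $A$ is determined by its values on powers of $e_1$, $e_2$ and $y^*y$.

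Let $s=v|s|$ be the polar decomposition, and put $V:=vh^{1/2}\in B^\infty$ and $h':=VV^*$. Then $V^*V=h$ and $hh'=0$. Define $\phi,\psi:A\to B^\infty$ by sending $e_1$ to $h$ and $e_2$ to $h'$, with
\[
\phi(y):=w_0V^*,\qquad\psi(y):=|w_0|V^*.
\]
These maps agree on $y^*y$, and hence on traces. By (ii) there is a unitary $U$ commuting with $h$ and $h'$ such that $Uw_0V^*=|w_0|V^*U$. Multiplying on the right by $V$ gives $Uw_0=|w_0|U_2$, where $U_2:=V^*UV$. Since $Vh=h'V$, the element $U_2$ commutes with $h$ and $U_2U_2^*=h^2$. So $u:=U_2^*U$ commutes with $h$, has $u^*u=h^2$, and satisfies $uw_0=U_2^*|w_0|U_2\geq0$. This gives \eqref{eq:u}.
\end{proof}

Balanced sets allow us to take convex combinations of quadratic estimates. It is crucial that the error does not depend on the number of terms.

\begin{lemma}\label{lem:glue}
Let $Q(y)$ be a finite real linear combination of expressions $|\sum_ja_jyb_j|^2$, with $a_j,b_j\in B^\infty$. For $i=1,\dots,m$, let $\Y_i$ be balanced and let $v_i\in B^\infty$ be self-adjoint, with $\sigma(Q(y))\geq\sigma(v_i)$ for all $y\in\Y_i$ and $\sigma\in T_\infty$. Let $\lambda_1,\dots,\lambda_m\geq0$ sum to $1$. Given $w\in B^\infty$ and $t,\e>0$, there are $y_i\in\Y_i$ such that $z:=t\sum_i\lambda_i^{1/2}y_i$ satisfies
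\[
\re\sigma(zw)+\sigma(Q(z)-|z|^4)\geq t^2\sum_i\lambda_i\sigma(v_i)-8t^4-\e,\quad\sigma\in T_\infty.
\]
\end{lemma}

\begin{proof}
Put $t_i:=t\lambda_i^{1/2}$, $\mu_i:=\sum_{j>i}t_j^2$ and
\[
G_i(z):=\re\sigma(zw)+\sigma(Q(z)-|z|^4-8\mu_i|z|^2).
\]
For a contraction $y$, the terms of degree at least two in $y$ in $\sigma(|z+t_iy|^4)$ add up to at most
\[
6t_i^2\|z\|_{2,\sigma}^2+4t_i^3\|z\|_{2,\sigma}+t_i^4\leq8t_i^2\|z\|_{2,\sigma}^2+3t_i^4.
\]
By traciality, the terms of degree one in $y$ in $G_i(z+t_iy)$ add up to $\re\sigma(yw_i)$, where $w_i$ depends on $z$ but not on $y$ or $\sigma$. As $\mu_{i-1}=\mu_i+t_i^2\leq t^2$, we get
\[
G_i(z+t_iy)\geq G_{i-1}(z)+\re\sigma(yw_i)+t_i^2\sigma(Q(y))-8t^2t_i^2.
\]
Starting from $z=0$, choose $y_1,\dots,y_m$ in turn with $\re\sigma(y_iw_i)\geq-\e/m$ for all $\sigma\in T_\infty$, and add the resulting inequalities.
\end{proof}

We now come to the main technical result. It will be applied in two settings.
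\begin{enumerate}[(I)]
\item $X$ contains no character, $A$ is separable, unital and nuclear, and $\phi,\psi:A\to B^\infty$ are $^*$-homomorphisms with $\tau\circ\phi\leq\tau\circ\psi$ on $A_+$ for all $\tau\in T_\infty$. Put $p:=\phi(1)$ and $q:=\psi(1)$. Let $\mathcal I$ be the set of contractions $x\in qB^\infty p$ with $x\phi(a)=\psi(a)x$ for all $a\in A$.
\item $X$ contains no finite dimensional trace. Put $p=q=1$, and let $\mathcal I$ be the set of self-adjoint contractions in $B^\infty$.
\end{enumerate}

\begin{proposition}\label{prop:main}
Suppose that $B^\infty$ has enough signs. In either setting, let $x_0\in\mathcal I$ and $b\in B^\infty$ satisfy $|x_0|b=b$. Then there is $x\in\mathcal I$ with $x^*x=p$ and $xb=x_0b$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to an increment.} Fix $\kappa\in(0,1)$ and put $t^2:=\kappa^3/36$. For $x\in\mathcal I$, write
\[
d:=p-|x|,\qquad d':=q-|x^*|,\qquad r:=\kappa^2(d-2\kappa)/4.
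\]
We will find $x'\in\mathcal I$ of the form $x[z]=x+d'^{1/2}zd^{1/2}$ with
\begin{equation}\label{eq:incr}
\tau(|x'|^2)\geq\tau(|x|^2)+t^2\tau(r)-9t^4,\quad\tau\in T_\infty.
\end{equation}
Since $p-|x|^2\leq2d$, this gives
\[
\tau(p-|x'|^2)-6\kappa\leq(1-t^2\kappa^2/8)\big(\tau(p-|x|^2)-6\kappa\big).
\]
If $|x|b=b$, then $db=0$, so $x'b=xb$. Hence $b^*|x'|^2b=b^*b$, and so $|x'|b=b$. Starting from $x_0$, finitely many increments therefore give $x\in\mathcal I$ with $xb=x_0b$ and $\tau(p-|x|^2)\leq7\kappa$ for all $\tau\in T_\infty$. As $\kappa$ is arbitrary, the $\e$-test then proves the proposition.

In setting (I), $d$ commutes with $\phi(A)$ and $d'$ commutes with $\psi(A)$. By Lemma \ref{lem:trunc}(i), $x[z]\in\mathcal I$ whenever $z$ is a contraction intertwining $\phi$ and $\psi$. So, by the $\e$-test, it is enough to find, for each finite $\F\subset A_{sa}$ and $K>0$, a contraction $z$ such that for all $\tau\in T_\infty$,
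\begin{equation}\label{eq:goal}
\tau(|x[z]|^2)-K\sum_{a\in\F}\|z\phi(a)-\psi(a)z\|_{2,\tau}^2\geq\tau(|x|^2)+t^2\tau(r)-9t^4.
\end{equation}
(The sum in \eqref{eq:goal} is then at most $11/K$.) In setting (II) we take $\F=\emptyset$ and require $z=z^*$.

\emph{Step 2: gluing.} Lift $x$ to contractions $x_n$, and lift $d,d'$ to elements with $0\leq d_n\leq1-|x_n|$ and $0\leq d_n'\leq1-|x_n^*|$. For instance, take $d_n=(1-|x_n|)^{1/2}p_n(1-|x_n|)^{1/2}$, where the $p_n$ are positive contractions lifting $p$. In setting (II), take $x_n=x_n^*$ and $d_n=d_n'$. Choose self-adjoint lifts $\phi_n(a),\psi_n(a)$ for $a\in\F$, and put $r_n:=\kappa^2(d_n-2\kappa)/4$. For $y\in B^\infty$, define
\[
Q_n(y):=|d_n'^{1/2}yd_n^{1/2}|^2-K\sum_{a\in\F}|y\phi_n(a)-\psi_n(a)y|^2.
\]
Call $v\in B_{sa}$ \emph{$n$-attainable} if there is a balanced set $\Y$, consisting of self-adjoint elements in setting (II), with $\sigma(Q_n(y))\geq\sigma(v)$ for all $y\in\Y$ and $\sigma\in T_\infty$. Steps 3 and 4 will prove the following.

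\smallskip
\noindent\textbf{Claim.} \emph{For each $\tau\in T_\infty$ there is a bounded sequence $(v_n)$, with $v_n$ being $n$-attainable, such that $\tau((v_n))>\tau(r)$.}
\smallskip

It follows that, for all large $n$, each $\rho\in X$ satisfies $\rho(v)>\rho(r_n)$ for some $n$-attainable $v$. Otherwise, a limit of counterexamples $\rho_n$ would contradict the claim. Fix such an $n$. As $X$ is compact and convex, the Hahn--Banach theorem gives one convex combination $v$ of $n$-attainable elements with $\rho(v)>\rho(r_n)$ for all $\rho\in X$. The same inequality holds for $\rho\in T_\infty$.

Apply Lemma \ref{lem:glue} with $w=2d_n^{1/2}x_n^*d_n'^{1/2}$ and $\e=t^4/2$, and then truncate using Lemma \ref{lem:trunc}(ii) and (iii). This gives a contraction $\check z\in B^\infty$ such that, for all $\sigma\in T_\infty$,
\[
\sigma(|x_n[\check z]|^2)-K\sum_{a\in\F}\|\check z\phi_n(a)-\psi_n(a)\check z\|_{2,\sigma}^2\geq\sigma(|x_n|^2+t^2r_n)-\tfrac{17}2t^4.
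\]
By \eqref{eq:limsup}, a sufficiently late term $z_n\in B$ of a sequence of contractions representing $\check z$ satisfies the same inequality for all $\sigma\in X$, with $9$ in place of $\frac{17}2$. In setting (II), all these elements can be taken self-adjoint. Then $z:=(z_n)$ satisfies \eqref{eq:goal}.

\emph{Step 3: the claim in setting {\rm(I)}.} Work in $\M=\pi_\tau(B^\infty)''$, with centre-valued trace $E$, and suppress $\pi_\tau$. Let $e:=\chi_{[\kappa,1]}(d)$ and $e':=\chi_{[\kappa,1]}(d')$. Then $\tau(e)\geq\tau(d)-\kappa$, so
\begin{equation}\label{eq:r}
\tau(r)<\kappa^2\tau(e)/4.
\end{equation}
Put $\phi_0:=\phi(\cdot)e$ and $\psi_0:=\psi(\cdot)e'$. The partial isometry in the polar decomposition of $x$ implements an equivalence between $\phi(\cdot)(p-e)$ and $\psi(\cdot)(q-e')$. So Lemma \ref{lem:limit}(ii) gives $E\circ\phi_0\leq E\circ\psi_0$ on $A_+$. Let $P:=(\phi_0\oplus\psi_0)(A)''\subset e\M e\oplus e'\M e'$. We also write $\phi_0,\psi_0$ for the two coordinate maps on $P$. By normality, $E\circ\phi_0\leq E\circ\psi_0$ on $P_+$.

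By Connes' theorem, $P$ is hyperfinite. Given $\delta>0$, choose a unital subalgebra $F=\bigoplus_lM_{m_l}$ of $P$, with matrix units $f^l_{ij}$, and elements $\theta_a\in F$ such that
\[
\|\phi_0(a)-\phi_0(\theta_a)\|_{2,\tau}<\delta,\qquad\|\psi_0(a)-\psi_0(\theta_a)\|_{2,\tau}<\delta,\qquad a\in\F.
\]
As $\M$ has no abelian summand, it has a projection $g$ with $\frac13\leq E(g)\leq\frac12$. By comparison, there is a projection $e_l\leq\phi_0(f^l_{11})$ with $E(e_l)=\min(E(g),E(\phi_0(f^l_{11})))$. Thus $\sum_lm_l\tau(e_l)\geq\tau(e)/3$, and there are partial isometries $s_l,w_l\in\M$ with
\[
s_l^*s_l=w_l^*w_l=e_l,\qquad s_l^2=0,\qquad w_lw_l^*\leq\psi_0(f^l_{11}).
\]
Define a row $\xi$ and a column $\zeta$, indexed by pairs $(l,i)$ with $1\leq i\leq m_l$, by
\[
\xi_{li}:=\kappa^{1/2}d'^{-1/2}\psi_0(f^l_{i1})w_l,\qquad\zeta_{li}:=\kappa^{1/2}e_l\phi_0(f^l_{1i})d^{-1/2},
\]
where the inverses are taken in $e'\M e'$ and $e\M e$. Both are contractions. For elements $c_l$, let $\Delta(c_l)$ denote the diagonal matrix in which $c_l$ is repeated $m_l$ times. View $F$ as an algebra of scalar block diagonal matrices, so that it commutes with every $\Delta(c_l)$. Since $d$ commutes with $\phi_0(P)$ and $d'$ commutes with $\psi_0(P)$,
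\begin{equation}\label{eq:frame}
\xi^*d'\xi=\zeta d\zeta^*=\kappa\Delta(e_l),\qquad\zeta\phi_0(\theta)=\theta\zeta,\qquad\psi_0(\theta)\xi=\xi\theta\quad(\theta\in F).
\end{equation}

Using Lemma \ref{lem:limit}(i), lift $\xi$ and $\zeta$ to contractive rows $\xi_n$ and columns $\zeta_n$ over $B$. Lift $s_l$ to contractions $s_{l,n}\in B$ of square zero, by projectivity of the cone over $M_2$ \cite{Lo93}. Write $h_{l,n}$ and $k_{l,n}$ for the elements associated to $s_{l,n}$. Both sequences lift $e_l$. Put $H_n:=\Delta(h_{l,n})$ and
\[
\Y_n:=\{\xi_n\Delta(c_l)\zeta_n:c_l\in\mathcal C(s_{l,n})\text{ for all }l\}.
\]
This set is balanced, as the $c_l$ can be chosen independently.

Let $y=\xi_nC\zeta_n\in\Y_n$, where $C=\Delta(c_l)$, and let $\sigma\in T_\infty$. Write $\Tr$ for the sum of the diagonal entries of a matrix. Then
\[
\sigma(|d_n'^{1/2}yd_n^{1/2}|^2)=\sigma\big(\Tr(C^*(\xi_n^*d_n'\xi_n)C(\zeta_nd_n\zeta_n^*))\big).
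\]
Replace the two inner factors by $\kappa H_n$ in turn, and use $C^*H_nCH_n=C^*C$. This shows that the expression is at least $\sigma(v_n')$, where
\[
v_n':=\kappa^2\sum_lm_l(2k_{l,n}^2-h_{l,n}^2)-\Tr|\xi_n^*d_n'\xi_n-\kappa H_n|-\Tr|\zeta_nd_n\zeta_n^*-\kappa H_n|.
\]
Next, put $S_{a,n}:=\zeta_n\phi_n(a)-\theta_a\zeta_n$ and $R_{a,n}:=\psi_n(a)\xi_n-\xi_n\theta_a$. Then
\[
y\phi_n(a)-\psi_n(a)y=\xi_nCS_{a,n}-R_{a,n}C\zeta_n.
\]
Consequently
\[
v_n:=v_n'-2K\sum_{a\in\F}(S_{a,n}^*S_{a,n}+R_{a,n}R_{a,n}^*)
\]
is $n$-attainable. By \eqref{eq:frame}, $\tau((v_n))\geq\kappa^2\tau(e)/3-4K|\F|\delta^2$. For small $\delta$, this exceeds $\tau(r)$ by \eqref{eq:r}.

\emph{Step 4: the claim in setting {\rm(II)}.} Define $e$ as before, so that \eqref{eq:r} holds. Now $\M$ is type II$_1$, so $e=s^*s+ss^*$ for a partial isometry $s$ with $s^2=0$. The contractions $\xi:=\kappa^{1/2}d^{-1/2}s$ and $\zeta:=\kappa^{1/2}s^*sd^{-1/2}$ satisfy
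\[
\xi^*d\xi=\zeta d\zeta^*=\kappa s^*s,\qquad\zeta d\xi=0.
\]
Lift $\xi,\zeta,s$ as before, and let $\Y_n:=\{\re(\xi_nc\zeta_n):c\in\mathcal C(s_n)\}$. This is balanced, because $\re\sigma((\re y)w)=\re\sigma(y\re w)$. For $g=d_n^{1/2}\xi_nc\zeta_nd_n^{1/2}$, we have
\[
\sigma((\re g)^2)=\tfrac12\sigma(|g|^2)+\tfrac12\re\sigma(g^2),\qquad|\sigma(g^2)|\leq\sigma(|\zeta_nd_n\xi_n|).
\]
Define $v_n'$ as in Step 3, with a single block of size one. Then $v_n:=\frac12(v_n'-|\zeta_nd_n\xi_n|)$ is $n$-attainable, and $\tau((v_n))=\kappa^2\tau(e)/4>\tau(r)$.
\end{proof}

Uniqueness follows at once. Note that only limit traces are needed in its hypothesis.

\begin{theorem}\label{thm:unique}
Suppose that $B^\infty$ has real rank zero or stable rank one. Let $A$ be separable and nuclear, and let $\phi,\psi:A\to B^\infty$ be $^*$-homomorphisms with $\tau\circ\phi=\tau\circ\psi$ for all $\tau\in T_\infty$. Then $\phi$ and $\psi$ are unitarily equivalent.

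Moreover, if $p,q\in M_m(B^\infty)$ are projections with $\tau(p)\leq\tau(q)$ for all $\tau\in T_\infty$, then $p\precsim q$. If equality holds for all $\tau\in T_\infty$, then $p\sim q$.
\end{theorem}

\begin{proof}
For $m\geq2$, the algebra $M_m(B)$ has no characters, and $M_m(B)^\infty=M_m(B^\infty)$ has enough signs by Proposition \ref{prop:signs}. After unitising, we may assume that $\phi$ and $\psi$ are unital. Apply Proposition \ref{prop:main} to $\phi\oplus0$ and $\psi\oplus0$ in $M_2(B^\infty)$, with $x_0=b=0$. This gives an isometry, and hence a unitary, in $B^\infty$ which intertwines $\phi$ and $\psi$. For the second statement take $A=\mathbb C$, and use faithfulness of $T_\infty$ in the case of equality.
\end{proof}

The same proposition recovers both rank conditions from the existence of enough signs.

\begin{proposition}\label{prop:ranks}
Suppose that $B^\infty$ has enough signs. If $X$ contains no character, then $B^\infty$ has stable rank one. If $X$ contains no finite dimensional trace, then $B^\infty$ has real rank zero.
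\end{proposition}

\begin{proof}
Let $w\in B^\infty$. Applying the $\e$-test to the contractions $w(|w|+\delta)^{-1}$ gives a contraction $x_0$ with $x_0|w|=w$, which is self-adjoint if $w$ is. Then $|x_0||w|=|w|$. Proposition \ref{prop:main}, in setting (I) with $A=\mathbb C$ and $p=q=1$, gives a unitary $x$ with $x|w|=w$. So $w$ is a limit of the invertibles $x(|w|+\delta)$. If $w=w^*$ and we use setting (II), then $x=x^*$, and these invertibles $w+\delta x$ are self-adjoint.
\end{proof}

For existence, we first need to know that the limit traces see all of $T(B^\infty)$. Under CPoU this is \cite[Proposition 2.5]{CETW}.

\begin{proposition}\label{prop:silly}
If $B^\infty$ has real rank zero, then $T(B^\infty)$ is the closed convex hull of $T_\infty$.
\end{proposition}

\begin{proof}
By Hahn--Banach, it suffices to show that $\rho(a)\leq\lambda:=\sup_{\tau\in T_\infty}\tau(a)$ for $a\geq0$ and $\rho\in T(B^\infty)$. By real rank zero, we may assume that $a$ has finite rational spectrum. Then $ma$ is a sum of projections $p_1,\dots,p_r$ for arbitrarily large $m\in\mathbb N$. By Theorem \ref{thm:unique}, $p_1\oplus\dots\oplus p_r$ is subequivalent to the sum of $\lceil m\lambda\rceil$ copies of $1$. Hence $\rho(a)\leq\lambda+1/m$.
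\end{proof}

Recall that $\lambda\in T(A)$ is \emph{amenable} if there are c.p.c.\ maps $\theta:A\to M_k$ which, on any given finite set and to any given tolerance, are multiplicative in the normalised $2$-norm and satisfy $\tr\circ\theta\approx\lambda$. All traces on a nuclear $C^*$-algebra are amenable \cite{Bro06}.

\begin{theorem}\label{thm:exist}
Suppose that $X$ contains no finite dimensional trace and that $B^\infty$ has real rank zero. Let $A$ be separable, and let $\alpha:T(B^\infty)\to T(A)$ be a continuous affine map taking values in the amenable traces. Then there is a $^*$-homomorphism $\phi:A\to B^\infty$ with $\tau\circ\phi=\alpha(\tau)$ for all $\tau\in T(B^\infty)$.
\end{theorem}

\begin{proof}
By Cuntz and Pedersen \cite{CP79}, every continuous affine $f:T(B^\infty)\to\mathbb R$ is given by evaluation at a self-adjoint element, whose norm can be taken arbitrarily close to $\|f\|_\infty$. In the two uses of the $\e$-test below, we encode trace conditions using lifts of such elements. The test gives the conditions on $T_\infty$, and Proposition \ref{prop:silly} extends them to all traces.

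We first show that every continuous affine $f:T(B^\infty)\to[0,1]$ is given by a projection. Fix $\delta>0$ and a positive contraction $a$ with $|\tau(a)-f(\tau)|<\delta$ for all $\tau$. By Proposition \ref{prop:silly}, every trace on $B^\infty$ restricts to an element of $X$, so $B^\infty$ has no finite dimensional representations. Perera and R\o rdam \cite{PR04} show that a unital $C^*$-algebra of real rank zero with this property contains a unital finite dimensional subalgebra $F$ whose simple summands all have size at least $1/\delta$. Averaging over the unitary group of $F$, we may assume that $a\in B^\infty\cap F'$. This algebra is isomorphic to a direct sum of corners of $B^\infty$, so it has real rank zero. Thus $a$ is within $\delta$ of an element $\sum_it_ip_i$, where $t_i\in[0,1]$ and the $p_i\in B^\infty\cap F'$ are orthogonal projections, each lying under the unit of one summand of $F$. Choose a projection $g_i$ in that summand with normalised rank within $\delta$ of $t_i$. Then $\sum_ip_ig_i$ is a projection whose trace is uniformly within $3\delta$ of $f$. Now apply the $\e$-test.

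Next fix a finite set $\F\subset A_{sa}$ and $\e>0$. By compactness, there are $\lambda_1,\dots,\lambda_m$ in the range of $\alpha$ such that, for every $\tau$, the set of probability vectors $(t_j)$ satisfying
\[
\Big|\sum_jt_j\lambda_j(a)-\alpha(\tau)(a)\Big|<\e,\quad a\in\F,
\]
is non-empty. The closures of these sets form a lower semicontinuous set-valued map with convex graph on the Choquet simplex $T(B^\infty)$. By Lazar's selection theorem \cite{La68}, such a map has a continuous affine selection $(f_1,\dots,f_m)$.

Choose c.p.c.\ maps $\theta_j:A\to M_{k_j}$ witnessing amenability of $\lambda_j$ for $(\F,\e)$, and projections $q_j\in B^\infty$ with $\tau(q_j)=f_j(\tau)/k_j$. By Theorem \ref{thm:unique}, $\bigoplus_jq_j^{\oplus k_j}\sim1$. So there is a unital $^*$-homomorphism $\eta:\bigoplus_jM_{k_j}\to B^\infty$ with $\tau\circ\eta=\sum_jf_j(\tau)\tr_{k_j}$. The map $\phi:=\eta\circ\bigoplus_j\theta_j$ satisfies
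\[
\|\phi(ab)-\phi(a)\phi(b)\|_{2,\tau}\leq\e,\qquad|\tau(\phi(a))-\alpha(\tau)(a)|\leq2\e
\]
for all $a,b\in\F$ and $\tau\in T(B^\infty)$. As $\eta$ has a c.p.c.\ lift, $\phi$ is represented by a sequence of c.p.c.\ maps $A\to B$. The $\e$-test completes the proof.
\end{proof}

We can now assemble the main results.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Clearly (i) implies (ii). By Propositions \ref{prop:signs} and \ref{prop:ranks}, each of (ii), (iii) and (iv) implies both (iii) and (iv). Theorems \ref{thm:unique} and \ref{thm:exist} give (iv)$\Rightarrow$(i). The last sentence of the theorem is contained in Theorem \ref{thm:unique} and Propositions \ref{prop:signs} and \ref{prop:ranks}.

Finally, (i) gives a unital embedding of $M_{2^\infty}$ into $B^\infty$. A finite dimensional representation $\pi$ of $B$ would give the finite dimensional representation $(b_n)\mapsto\lim_\omega\pi(b_n)$ of $B^\infty$, which is then impossible.
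\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Stable rank one and real rank zero pass to $\ell^\infty(B)$, and hence to $B^\infty$.

Let $B=C(K,D)$, so that $T(B)$ consists of the probability measures on $K$, and $\M:=\pi_\tr(D)''$ is a II$_1$ factor. Fix $w\in B_{sa}$ and $\delta>0$. By Popa's theorem \cite{Po95}, $\M^\omega$ contains a self-adjoint contraction $g$ with non-atomic distribution which is free from the separable set $w(K)$. By \cite{BV98}, each $w(y)+\delta g$ has non-atomic distribution. Dini's theorem gives a continuous $\chi:\mathbb R\to[0,1]$, equal to $1$ near $0$, with $\tr(\chi(w(y)+\delta g))<\delta$ for all $y\in K$. By Kaplansky's density theorem and equicontinuity in $y$, the same holds with $g$ replaced by a self-adjoint contraction $g_0\in D$. Put $w':=w+\delta g_0$. A continuous approximation to the sign function, applied to $w'$, gives a self-adjoint contraction $c$ with $\|c|w'|-w'\|\leq\delta$ and $\sup_\tau\tau(1-c^2)\leq\delta$. Doing this termwise with $\delta\to0$ shows that every self-adjoint $w\in B^\infty$ equals $c|w|$ for a self-adjoint unitary $c$. So (iv) holds, as in Proposition \ref{prop:ranks}.

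Finally, let $B$ be separable and nuclear. Uniform property $\Gamma$ gives CPoU \cite[Theorem 1.4]{TC}, and hence (i) by \cite[Theorems 2.2 and 2.6]{CETW}. Conversely, (i) gives a unital $^*$-homomorphism $\phi:B\otimes M_k\to B^\infty$ inducing $\tau\mapsto\tau|_B\otimes\tr_k$, with $B$ unitised if necessary. By uniqueness, we may assume that $\phi(b\otimes1)=b$. So $M_k$ embeds unitally in $B^\infty\cap B'$ for all $k$, and its diagonal projections witness uniform property $\Gamma$.
\end{proof}

\section{Examples}

In this section $X=T(B)$. The completion $\overline B$ is the subalgebra of $B^\infty$ given by the bounded sequences which are Cauchy for $\|\cdot\|_{2,T(B)}:=\sup_{\tau\in T(B)}\|\cdot\|_{2,\tau}$.

The first example is of the type introduced by Villadsen \cite{Vi99}. As in \cite{To}, we use characteristic classes to force bundle maps to vanish.

Put $k_n:=144^n-1$. Let $E_1$ be the trivial line bundle over a point $Z_1$. Suppose that a Hermitian vector bundle $E_n$ of rank $r_n$ over $Z_n$ and a point $z_n\in Z_n$ are given. Set $r_{n+1}:=(k_n+1)r_n$ and
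\[
Z_{n+1}:=Z_n^{k_n}\times\big(\mathbb{CP}^{nr_{n+1}^2}\big)^{k_n+1},\qquad E_{n+1}:=\bigoplus_{j=0}^{k_n}\pi_j^*E_n\otimes H_j.
\]
Here $H_0,\dots,H_{k_n}$ are the tautological line bundles of the projective spaces, $\pi_1,\dots,\pi_{k_n}:Z_{n+1}\to Z_n$ are the coordinate projections, and $\pi_0$ is constant with value $z_n$. Let $B_n$ be the section algebra of $\mathrm{End}(E_n)$, and let $B$ be the inductive limit along the unital embeddings $b\mapsto\bigoplus_j\pi_j^*b\otimes1$.

Choose the points so that, for each $m$, the images in $Z_m$ of the $z_n$ with $n\geq m$ under the iterated maps $\pi_1$ are dense. A non-zero element of $B_m$ is then non-zero at some $z_n$, so it vanishes nowhere in $B_{n+1}$. Hence $B$ is simple.

For $s\leq n$, the construction splits $E_n$ into orthogonal subbundles $F_J$ of rank $r_s$, indexed by words $J=(j_s,\dots,j_{n-1})$. Call $J$ \emph{good} if none of its letters is $0$. The proportion of good words is at least $1-\sum_m144^{-m}=142/143$. The same bound holds among the words with a prescribed non-zero first letter.

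\begin{lemma}\label{lem:euler}
Let $s\leq n$. For any $s$ elements of $B_n$, there is a point of $Z_n$ at which they all leave $F_J$ invariant for every good $J=(j_s,\dots,j_{n-1})$.
\end{lemma}

\begin{proof}
Let $W_n:=\bigoplus_{J\text{ good}}\mathrm{Hom}(F_J,F_J^\perp)$. The given elements define a section of $W_n^{\oplus s}$, and we need a zero of it. So it suffices to show that the rational Euler class satisfies $e(W_n)^s\neq0$. This is trivial for $n=s$, when $W_n=0$ and $e(W_n)=1$.

Writing $P:=\bigoplus_{J\text{ good}}F_J\subset E_n$, we have $W_{n+1}\cong\big(\bigoplus_{j\geq1}\pi_j^*W_n\big)\oplus W'$, where
\[
W':=\bigoplus_{j\geq1}\bigoplus_{i\neq j}\mathrm{Hom}(\pi_j^*P,\pi_i^*E_n)\otimes H_j^*\otimes H_i.
\]
Modulo classes of positive degree from $Z_n^{k_n}$, the class $e(W')^s$ is a product of at most $sr_{n+1}^2\leq nr_{n+1}^2$ linear forms $c_1(H_i)-c_1(H_j)$ with $i\neq j$. This product is non-zero, by the choice of the dimension of the projective spaces. By induction and the K\"unneth formula, $\prod_{j\geq1}\pi_j^*e(W_n)^s\neq0$. So the component of $e(W_{n+1})^s$ of lowest degree over $Z_n^{k_n}$ is non-zero.
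\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}{\rm(i)}]
For $y\in Z_n$, let $\tr_y$ be the normalised trace on $B_n$ at $y$. If we take one such trace for each large $n$ and extend them to states on $B$, then every cluster point is a trace.

Let $b\in B_m$ be a contraction and let $n\geq m$. Apply Lemma \ref{lem:euler} with $s=1$, so that the $F_J$ are line bundles, to obtain a point $y$. If $P$ is the projection onto the good lines, then $Pb(y)P$ is normal, and it is within $2/\sqrt{143}<1/5$ of $b(y)$ in $2$-norm. Hence $\|b^*b-bb^*\|_{2,\tr_y}\leq4/5$. Taking limits, every contraction $b\in B$ has $\|b^*b-bb^*\|_{2,\tau}\leq4/5$ for some $\tau\in T(B)$. So every contraction in $B^\infty$ satisfies this estimate for some limit trace. The matrix unit $e_{12}$ of a unital copy of $M_2$ would not.

Now let $p\in B_{s+1}$ be the projection onto the summands of $E_{s+1}$ indexed by a non-empty set $I\subset\{1,\dots,k_s\}$. It has constant trace $\lambda=|I|/144^s$. Let $\Sigma(p)$ be the set of states $\rho$ on $B$ such that $\rho(p)=1$ and $\rho\leq(2/\lambda)\tau$ for some $\tau\in T(B)$. This set is compact and $\|\cdot\|_{2,T(B)}$-equicontinuous, so it extends to a compact set of states on $\overline B$. We claim that:
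\begin{center}
\emph{any $s$ self-adjoint elements of $\overline B$ lie in the centraliser of some $\rho\in\Sigma(p)$.}
\end{center}
By compactness and equicontinuity, we may assume that the elements lie in some $B_m$. For large $n$, take $y\in Z_n$ from Lemma \ref{lem:euler}. Let $P_n\leq p$ be the projection onto the sum of the good $F_J$ with $j_s\in I$. It commutes with the given elements at $y$, and $\tr_y(P_n)\geq\lambda/2$. Any cluster point of extensions to $B$ of the states $\tr_y(P_n\,\cdot\,)/\tr_y(P_n)$ proves the claim.

Let $q_s$ be such a projection with $\lambda=1/2$, and put $q:=(q_s)\in B^\infty$. Given a finite set $\F\subset B^\infty_{sa}$, choose self-adjoint lifts, and for $s\geq|\F|$ choose $\rho_s\in\Sigma(q_s)$ centralising their $s$-th terms. Then $(b_s)\mapsto\lim_\omega\rho_s(b_s)$ is dominated by four times a limit trace, so it defines a state on $B^\infty$. This state centralises $\F$ and takes the value $1$ at $q$. A cluster point as $\F$ increases is a trace with value $1$ at $q$, whereas all limit traces have value $1/2$ there.

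Finally, let $p_s$ be the projection given by $I=\{1\}$, so that $\|p_s\|_{2,T(B)}=12^{-s}$. Put $a_m:=1-(1+p_1+\dots+p_m)^{-1}$. The resolvent identity gives $\|a_m-a_{m-1}\|_{2,T(B)}\leq12^{-m}$. So $(a_m)$ defines $a\in\overline B$ with $\|a\|_{2,T(B)}\leq1/11$. By operator monotonicity, $a\geq p_s/2$ for every $s$. By the claim, each finite subset of $\overline B_{sa}$ is centralised by a state $\rho$ with $\rho(a)\geq1/2$. A cluster point of these states is a trace $\rho$ on $\overline B$ with $\rho(a)\geq1/2$. If $\rho$ were $\|\cdot\|_{2,T(B)}$-continuous, then $\rho(a)=\lim_m\rho(a_m)\leq1/11$.
\end{proof}

The second example twists the CAR algebra by an ergodic action. The cohomological computation is the one familiar from hyperplane mass partition problems (see \cite{MVZ}).

\begin{proof}[Proof of Theorem \ref{thm:C}{\rm(ii)}]
Let $G:=\prod_{i\geq1}\{\pm1\}$ act on $C:=\bigotimes_{j\geq1}M_2$, with coordinates $2j-1$ and $2j$ acting on the $j$-th factor by conjugation by two anticommuting Pauli matrices. The elementary tensors of Pauli matrices and identities are self-adjoint unitaries which span a dense subspace of $C$. They can be indexed as $u_S$, for finite $S\subset\mathbb N$, so that $u_\emptyset=1$ and $g\cdot u_S=(\prod_{i\in S}g_i)u_S$.

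Let $G$ act antipodally in each coordinate of the product of spheres $Y:=\prod_{i\geq1}\mathbb S^{2^{i-1}}$, and set
\[
B:=\{b\in C(Y,C):b(gy)=g\cdot b(y)\text{ for all }g\in G,\ y\in Y\}.
\]
This is separable and unital. It is nuclear, being the fixed point algebra of a compact group action on a nuclear $C^*$-algebra. Evaluation at $y^0\in Y$ maps $B$ onto $C$, as one sees from the functions $y\mapsto\prod_{i\in S}\langle y_i,y_i^0\rangle u_S$. So $B$ is a continuous field over $K:=Y/G=\prod_i\mathbb{RP}^{2^{i-1}}$ with all fibres isomorphic to $C$. In particular, it has no finite dimensional representations, and its extreme traces are the traces $b\mapsto\tr(b(y))$, which form a copy of $K$. By \cite{Oz13}, $\overline B$ is a $W^*$-bundle over $K$ whose fibres are the hyperfinite II$_1$ factor.

We show that every self-adjoint $b\in B$ is scalar at some point. The function $b_S(y):=\tr(u_Sb(y))$ is a section of a real line bundle over $K$ with first Stiefel--Whitney class $\sum_{i\in S}t_i$, where $t_i$ generates the mod $2$ cohomology of the $i$-th projective space. Fix $n$, and fix all coordinates after the $n$-th. The sum of these line bundles over $\emptyset\neq S\subset\{1,\dots,n\}$ has top Stiefel--Whitney class
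\[
\prod_{S}\sum_{i\in S}t_i\in\mathbb F_2[t_1,\dots,t_n]/(t_i^{2^{i-1}+1}:i\leq n).
\]
There are $2^{i-1}$ sets $S$ with largest element $i$. So, for the lexicographic order with $t_n>\dots>t_1$, the leading monomial of this product is $\prod_it_i^{2^{i-1}}$, and the class is non-zero. Hence these $b_S$ have a common zero. By compactness, all the $b_S$ with $S\neq\emptyset$ vanish at some $y$, and then $b(y)$ is scalar.

Now let $p\in B^\infty$ be a projection. Lift it to self-adjoint elements $b_n$, and choose $y_n$ with $b_n(y_n)$ scalar. A limit $\tau$ of the traces at the points $y_n$ satisfies $\tau(p)=\tau(p^2)=\tau(p)^2$, so $\tau(p)\in\{0,1\}$. Thus neither $B^\infty$ nor its subalgebra $\overline B$ has a projection of constant trace $1/2$. A trivial bundle with II$_1$ factor fibre does have one.
\end{proof}

\end{document}
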